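\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\Real}{\mathbb R}
\newcommand{\Integer}{\mathbb Z}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}
\title[Global uniqueness of the Eight]
{Global uniqueness of the Eight for any odd number of bodies - a proof
without a computer}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study figure eight choreographies of $N$ equal masses, for every odd
$N\ge3$ and every potential $1/r^\alpha$, $\alpha>0$. We prove that there is
exactly one doubly symmetric solution whose first quarter moves monotonically
to the right above the horizontal axis. It has a single self-intersection. Up
to isometries it is the only minimizer of the action among centrally symmetric
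choreographies, in any dimension, and it is nondegenerate. For three bodies it
is the only doubly symmetric solution with a single self-intersection, and it
is also the only minimizer in the $\Integer_6$ class. This answers questions
of Chenciner.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}
The subject of this paper is the uniqueness of the figure eight orbit. For $N$
unit masses at points $q_0,\dots,q_{N-1}\in\Real^d$ and an exponent $\alpha>0$
the equations of motion are
\begin{equation}\label{eq:nbp}
 \ddot q_i=\sum_{j\ne i}\frac{q_j-q_i}{r_{ij}^{\alpha+2}},\qquad
 r_{ij}=|q_i-q_j|.
\end{equation}
Newton's law corresponds to $\alpha=1$.

A {\em simple choreography} is a solution without collisions of the form
$q_k(t)=q(t+kT/N)$, where $q$ is a $T$-periodic loop. We then say that $q$ is a
{\em solution}. A planar loop $q=(x,y)$ will be called {\em doubly symmetric}
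if
\begin{equation}\label{eq:sym}
 q(t+T/2)=(-x(t),y(t)),\qquad q(T/2-t)=(x(t),-y(t)).
\end{equation}
Such a loop is {\em odd}: $q(-t)=-q(t)$. For even $N$ every odd loop has a
collision at $t=0$, so only odd $N$ is of interest here.

For three bodies the Eight was discovered numerically by Moore \cite{M}.
Chenciner and Montgomery \cite{CM} obtained it by minimizing the action over
doubly symmetric loops (the $D_6$ class). Kapela and Zgliczy\'nski \cite{KZ}
proved with computer assistance that there is a locally unique doubly symmetric
Eight with convex lobes. An analytic proof of convexity is due to Fujiwara and
Montgomery \cite{FM}. Ferrario and Terracini \cite{FT} constructed minimizers
of this type for all odd $N$, and Yu \cite{Y} constructed linear chains for
all $N$, leaving open the exact number of their lobes.

Less is known about global uniqueness. Montgomery \cite{Mo} proved it for $N=3$
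and $\alpha=2$. For $N=3$ and $\alpha=1$, Stavriianov \cite{St} has recently
shown, by a large interval computation, that the minimizer in the planar $D_6$
class is unique and nondegenerate. This is the result closest to ours. It does
not address solutions which are not minimizers. Nor does it address the
questions of Chenciner \cite[Section 4.2]{Ch}, whether the minimizers for the
subgroups $D_3$ and $\Integer_6$ have the full symmetry, and whether the $D_6$
minimizer in $\Real^3$ is planar. We know of no uniqueness result for $N\ge5$.

In Section~\ref{sec:eight} we treat all odd $N$ and all $\alpha>0$. We show
that the Eight is unique among {\em solutions} of its shape, with no
assumption of minimality or closeness to a given orbit. We also show that it
is the only minimizer among odd loops (for $N=3$ this is the $D_3$ class), in
every dimension. In Section~\ref{sec:three} we take $N=3$. There we replace
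the condition on the shape by a topological one and settle the $\Integer_6$
class. Thus all three questions above have a positive answer.

No computer is used. The proofs rest on the convexity of the action as a
function of the Gram kernel $q(s)\cdot q(t)$. This reduces uniqueness to the
sign of a quadratic form on scalar functions, which we determine with the tools
of Section~\ref{sec:tools}. Several ideas come from earlier work. Gram matrices
serve as coordinates for the $N$-body problem in \cite{AC}. Convexity in the
squared distances is used in \cite{BT} to show that the regular polygon
minimizes the action among all choreographies. Our quadratic form is an analogue
of the stress matrix of a tensegrity framework, and deducing uniqueness from
its semidefiniteness is an idea of Connelly \cite{Co}. Monotonicity of the
coordinate $x$ is the key constraint in \cite{Y}.

\section{Two positivity tools}
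\label{sec:tools}

\subsection{Notation}
We fix an odd $N\ge3$, $\alpha>0$ and $T>0$, and we put $\ell=T/4$. Let $H$ be
the real Sobolev space $H^1(\Real/T\Integer)$. For $j=1,\dots,N-1$ we write
\[
 \Delta_jf(t)=f(t+jT/N)-f(t).
\]
Let $\phi(s)=\alpha^{-1}s^{-\alpha/2}$, $\phi(0)=\infty$. The action per body
of the choreography generated by a loop $p\in H^d$ is
\[
 A(p)=\frac12\int_0^T|\dot p|^2\,dt
      +\frac12\sum_{j}\int_0^T\phi(|\Delta_jp|^2)\,dt .
\]
A loop $q$ without collisions is a solution if and only if
$\ddot q=\sum_j|\Delta_jq|^{-\alpha-2}\Delta_jq$. Solutions are real analytic.

We split $H=X\oplus Y\oplus Z\oplus W$ according to the following table.
\begin{center}
\begin{tabular}{|c|c|c|}\hline
 & $f(t+T/2)=-f(t)$ & $f(t+T/2)=f(t)$\\\hline
 $f$ odd & $X$ & $Y$\\
 $f$ even & $W$ & $Z$\\\hline
\end{tabular}
\end{center}
The doubly symmetric loops form the space $X\times Y$. Restriction to
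$[0,\ell]$ identifies $X$ with $\{f\in H^1(0,\ell):f(0)=0\}$, $Y$ with
$H^1_0(0,\ell)$, and $Z$ with $H^1(0,\ell)$.

\subsection{The Perron--Frobenius theorem}

\begin{thm}\cite[Theorem XIII.43]{RS}\label{thm:PF}
Let $B$ be a compact, self-adjoint, positive semidefinite operator on
$L^2(\mu)$, where $\mu\ne0$ is a finite measure. Assume that $Bg>0$ a.e.\
whenever $g\ge0$, $g\ne0$. Then $\|B\|$ is a simple eigenvalue, with an
eigenfunction which is positive a.e.
\end{thm}

By orthogonality, no other eigenvalue of $B$ has a nonnegative eigenfunction.

\subsection{A nonlocal maximum principle}
Let $(\Omega_0,\mu)$ be a finite measure space. Let
$I_\omega=[a(\omega),b(\omega)]\subset[0,\ell]$ be intervals depending
measurably on $\omega\in\Omega_0$. Define an operator $K$ on $L^2(0,\ell)$ and
a bilinear form $P$ on $H^1_0(0,\ell)$ by
\begin{equation}\label{eq:KP}
 Ku=\int_{\Omega_0}\one_{I_\omega}\Big(\int_{I_\omega}u\Big)\,d\mu,
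 \qquad P(f,g)=\langle(1-K)\dot f,\dot g\rangle .
\end{equation}
Thus $P(f,f)=\int_0^\ell\dot f^2-\int_{\Omega_0}(f(b)-f(a))^2\,d\mu$. If
$\|K\|<1$, then $P$ is a scalar product equivalent to the usual one.

\begin{lem}\label{lem:max}
Assume that $\|K\|<1$. Let $\nu\ne0$ be a finite positive measure on
$(0,\ell)$, and let $f\in H^1_0(0,\ell)$ satisfy $P(f,g)=\int g\,d\nu$ for all
$g\in H^1_0(0,\ell)$. Then $f>0$ on $(0,\ell)$, and $\dot f=Uv$ a.e., where
$U\ge1$ is bounded and $v$ is nonincreasing.
\end{lem}

\noindent\textbf{Proof:}
We have $\int g\,d\nu=\int_0^\ell\dot g(s)\,\nu((s,\ell))\,ds$, and $\dot g$ is
an arbitrary $L^2$ function of mean zero. Hence
\[
 \dot f-K\dot f=h,\qquad h(s)=\nu((s,\ell))+\mathrm{const},
\]
and $h$ is bounded and nonincreasing. Put $U=\sum_{n\ge0}K^n\one$. Then
$U-KU=1$, and $U\ge1$ because the kernel of $K$ is nonnegative. Since $K$ maps
$L^2$ into $L^\infty$, both $U$ and $v=\dot f/U$ are bounded.

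Let $m_\omega=\int_{I_\omega}U$ and $m=\int m_\omega\,d\mu$. Let $R_\omega v$
be equal to $v$ outside $I_\omega$ and to the mean
$m_\omega^{-1}\int_{I_\omega}Uv$ on $I_\omega$. (If $m_\omega=0$, let
$R_\omega v=v$.) Then
\[
 h=Uv-K(Uv)=v+v\,KU-K(Uv)=v+\int_{\Omega_0}m_\omega\,(v-R_\omega v)\,d\mu ,
\]
that is
\[
 v=\frac1{1+m}\Big(h+\int_{\Omega_0}m_\omega\,R_\omega v\,d\mu\Big).
\]
As a function of $v$, the right hand side is a contraction of $L^\infty$ with
constant $m/(1+m)$. Each $R_\omega$ sends nonincreasing functions to
nonincreasing ones, so the contraction preserves the closed set of such
functions. Hence its fixed point $v$ is nonincreasing.

It follows that $f$ is a concave function of the variable $\int_0^sU$. It
vanishes at both ends, and $f\ne0$ because $\nu\ne0$. So $f>0$ on $(0,\ell)$.
\qed

\section{The Eight - existence, global uniqueness and minimality}
\label{sec:eight}
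Let $\Lambda_d=(X\oplus Y\oplus Z)^d$. This space contains all odd loops in
$\Real^d$. Our main result is the following.

\begin{thm}\label{thm:eight}
Let $N\ge3$ be odd, $\alpha>0$ and $T>0$.
\begin{enumerate}
\item There is exactly one doubly symmetric solution $q_*=(x_*,y_*)$ such that
\begin{equation}\label{eq:shape}
 \dot x_*\ge0\quad\text{and}\quad y_*\ge0\qquad\text{on }[0,T/4].
\end{equation}
\item We have $\dot x_*>0$ on $[0,T/4)$. There is $t_*\in(0,T/4)$ such that
$\dot y_*>0$ on $[0,t_*)$ and $\dot y_*<0$ on $(t_*,T/4]$. The curve $q_*$ is
immersed and has exactly one self-intersection, which is transversal.
\item For every $d\ge2$ the minimizers of $A$ on $\Lambda_d$ are exactly the
loops $Mq_*+c$, where $M:\Real^2\to\Real^d$ is a linear isometric embedding and
$c\in\Real^d$.
\item The Hessian of $A$ at $q_*$ is nonnegative on $\Lambda_2$ and vanishes
only on infinitesimal rotations and translations of $q_*$. In particular it is
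positive on nonzero doubly symmetric variations.
\end{enumerate}
\end{thm}

\begin{rem}
A doubly symmetric loop which runs once around a figure eight with convex lobes
satisfies (\ref{eq:shape}) after reflections in the axes. So for $N=3$,
$\alpha=1$ the orbit of \cite{KZ}, rescaled to period $T$, is $q_*$. By (3) so
is the orbit of \cite{CM}. The spatial $D_6$ class of
\cite[Section 4.2(iv)]{Ch} is $X\times Y\times Z\subset\Lambda_3$, so (3) also
shows that its minimizers are planar.
\end{rem}

\subsection{The quadratic form of a solution}
By a {\em weight} we mean a family $w_1,\dots,w_{N-1}$ of positive continuous
$T$-periodic functions with $w_{N-j}(t+jT/N)=w_j(t)$. It defines a form on $H$,
\[
 Q(f,g)=\int_0^T\dot f\dot g\,dt
   -\frac12\sum_j\int_0^Tw_j\,\Delta_jf\,\Delta_jg\,dt,\qquad Q(f)=Q(f,f).
\]
We call $f$ a {\em null vector} if $Q(f,g)=0$ for all $g\in H$. Shifting the
time in the terms with $g(t+jT/N)$ and integrating by parts, we see that this
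is equivalent to $\ddot f=\sum_jw_j\Delta_jf$. A solution $q$ has the weight
$w_j=|\Delta_jq|^{-\alpha-2}$, and its coordinates are null vectors of the
corresponding form.

\begin{lem}\label{lem:convex}
Let $q$ be a solution and $Q$ its form. For every $d$ and every loop
$p=(p^1,\dots,p^d)\in H^d$,
\[
 A(p)\ge A(q)+\frac12\sum_{k=1}^dQ(p^k).
\]
Equality holds if and only if $|\Delta_jp(t)|=|\Delta_jq(t)|$ for all $j$ and
$t$.
\end{lem}

\noindent\textbf{Proof:}
The function $\phi$ is strictly convex and $\phi'(|\Delta_jq|^2)=-w_j/2$. Hence
\[
 \phi(|\Delta_jp|^2)+\tfrac12w_j|\Delta_jp|^2\ge
 \phi(|\Delta_jq|^2)+\tfrac12w_j|\Delta_jq|^2,
\]
with equality only where $|\Delta_jp|=|\Delta_jq|$. Integration and summation
over $j$ give $A(p)-\frac12\sum_kQ(p^k)\ge A(q)-\frac12\sum_kQ(q^k)$. Finally,
$Q(q^k)=0$ for every $k$.
\qed

\medskip
A weight is {\em symmetric} if also $w_j(t+T/2)=w_j(t)$ and
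$w_j(-t)=w_{N-j}(t)$. Doubly symmetric solutions have symmetric weights. For a
symmetric weight the form $Q$ is invariant under $t\mapsto-t$ and
$t\mapsto t+T/2$, so the spaces $X,Y,Z,W$ are mutually $Q$-orthogonal. If $V$
is one of them, then $f\in V$ is a null vector as soon as $Q(f,\cdot)$ vanishes
on $V$. When $Q\ge0$ on $V$, this is equivalent to $Q(f)=0$.

\subsection{The sign of the form}
In this subsection $w$ is any symmetric weight. We first rewrite $Q$ on the
interval $[0,\ell]$. Let $\delta(t)\in[0,\ell]$ be the distance from $t$ to
$\frac T2\Integer$, and put
\[
 \sigma_X(t)=\sgn\sin(2\pi t/T),\qquad \sigma_Y(t)=\sgn\sin(4\pi t/T),\qquad
 \sigma_Z(t)=1.
\]
For $V=X,Y,Z$ and $f\in V$ we have $f(t)=\sigma_V(t)f(\delta(t))$.

Let $\Omega=[0,T)\times\{1,\dots,N-1\}$, with the measure
$d\mu=\frac18w_j(t)\,dt$. For $\omega=(t,j)$ let $a\le b$ be the numbers
$\delta(t)$ and $\delta(t+jT/N)$ in increasing order. They belong to $(0,\ell)$
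for almost all $\omega$. Let $\Omega_V$ be the set where
$\sigma_V(t)\sigma_V(t+jT/N)=-1$. Then for $f\in V$
\begin{equation}\label{eq:fold}
 \frac14Q(f)=\int_0^\ell\dot f^2
   -\int_{\Omega\setminus\Omega_V}(f(b)-f(a))^2\,d\mu
   -\int_{\Omega_V}(f(b)+f(a))^2\,d\mu .
\end{equation}

For $V=X$ and $V=Z$ we express this through $\dot f$. Put
$k_\omega=\one_{[a,b]}$ for $\omega\notin\Omega_V$ and
$k_\omega=\one_{[0,a]}+\one_{[0,b]}$ for $\omega\in\Omega_V$. Since
$\Omega_Z=\emptyset$, and $f(0)=0$ for $f\in X$, we get in both cases
\[
 \tfrac14Q(f)=\langle(1-K_V)\dot f,\dot f\rangle,
\]
where $K_V$ is the operator on $L^2(0,\ell)$ with the bounded nonnegative kernel
\[
 K_V(s,s')=\int_\Omega k_\omega(s)k_\omega(s')\,d\mu .
\]
It is compact, self-adjoint and positive semidefinite.

\begin{lem}\label{lem:X}\mbox{}
\begin{enumerate}
\item[a.] If $Q\ge0$ on $X$, then all null vectors in $X$ are multiples of one
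null vector $f\in X$ (possibly zero) with $\dot f\ge0$ on $(0,\ell)$.
\item[b.] Let $f\in X$ be a nonzero null vector with $\dot f\ge0$ on
$(0,\ell)$. Then $Q\ge0$ on $X$, and $\dot f>0$ on $[0,\ell)$.
\item[c.] If $Q\ge0$ on $X$, then $\|K_Z\|<1$. In particular $Q(f)>0$ for every
nonconstant $f\in Z$.
\end{enumerate}
\end{lem}

\noindent\textbf{Proof:}
Take $j=(N+1)/2$ and $t$ close to $T/4$. Then $t+jT/N$ is close to
$3T/4+T/(2N)$, which lies in $(T/2,T)$. So $(t,j)\in\Omega_X$, and $b$ is close
to $\ell$. Consequently, for every $s_0<\ell$,
\begin{equation}\label{eq:kernel}
 K_X(s,s')\ge\mu\{\omega\in\Omega_X:b>s_0\}>0\qquad\text{for }s,s'\in[0,s_0].
\end{equation}
Thus Theorem~\ref{thm:PF} applies to $K_X$. The map $f\mapsto\dot f$ is a
bijection from $X$ onto $L^2(0,\ell)$. So $Q\ge0$ on $X$ if and only if
$\|K_X\|\le1$, and $f\in X$ is a null vector if and only if
$K_X\dot f=\dot f$. This gives (a) and the first claim of (b). By
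(\ref{eq:kernel}), in case (b) the function $\dot f=K_X\dot f$ is bounded below
a.e.\ by a positive constant on each $[0,s_0]$. Null vectors are of class
$C^2$, so the second claim follows.

For (c), let $u$ be a unit eigenfunction of $K_Z$ with eigenvalue $\|K_Z\|$.
The kernels satisfy $0\le K_Z(s,s')\le K_X(s,s')$, hence
\[
 \|K_Z\|\le\langle K_Z|u|,|u|\rangle\le\langle K_X|u|,|u|\rangle\le1 .
\]
Suppose that $\|K_Z\|=1$. Then $K_X|u|=|u|$, so $|u|>0$ a.e. For almost all
$\omega\in\Omega_X$ we get $\int_0^a|u|+\int_0^b|u|>\int_a^b|u|$. Since
$\mu(\Omega_X)>0$, the middle inequality is strict, a contradiction.
\qed

\medskip
On $Y$ the two kinds of terms in (\ref{eq:fold}) have to be treated separately.
The differences are handled by Lemma~\ref{lem:max}, whose hypothesis comes from
the information on $X$. The sums are handled by Theorem~\ref{thm:PF}.

\begin{lem}\label{lem:Y}
Assume that $Q\ge0$ on $X$.
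\begin{enumerate}
\item[a.] If $Q\ge0$ on $Y$, then all null vectors in $Y$ are multiples of one
null vector $f\in Y$ (possibly zero) with $f\ge0$ on $(0,\ell)$.
\item[b.] Let $f\in Y$ be a nonzero null vector with $f\ge0$ on $(0,\ell)$.
Then $Q\ge0$ on $Y$. Moreover $f>0$ on $(0,\ell)$, and $\dot f=Uv$ a.e.\ on
$(0,\ell)$, with $U\ge1$ and $v$ nonincreasing.
\end{enumerate}
\end{lem}

\noindent\textbf{Proof:}
Define $K$ and $P$ by (\ref{eq:KP}) with $\Omega_0=\Omega\setminus\Omega_Y$. As
quadratic forms $0\le K\le K_Z$, so $\|K\|<1$ by Lemma~\ref{lem:X}.c. We use
$P$ as the scalar product on $Y=H^1_0(0,\ell)$.

We have $\mu(\Omega_Y)>0$, because $(t,1)\in\Omega_Y$ for $t$ close to
$T/4-T/(2N)$. Let
\[
 S:Y\to L^2(\Omega_Y,\mu),\qquad Sf=f(a)+f(b),\qquad B=SS^*.
\]
The operator $S$ is compact, because $H^1_0(0,\ell)$ embeds compactly in
$C[0,\ell]$. By (\ref{eq:fold}),
\[
 \tfrac14Q(f)=P(f,f)-\|Sf\|^2 .
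\]
So $Q\ge0$ on $Y$ if and only if $\|B\|\le1$. The null vectors in $Y$ are the
solutions of $f=S^*Sf$, and $S$ maps them bijectively onto $\ker(B-1)$, with
inverse $S^*$.

Let $g\ge0$, $g\ne0$. Then $f=S^*g$ satisfies, for all $\psi\in Y$,
\[
 P(f,\psi)=\int_{\Omega_Y}g\,(\psi(a)+\psi(b))\,d\mu=\int\psi\,d\nu,
\]
where $\nu$ is a nonzero finite positive measure on $(0,\ell)$. By
Lemma~\ref{lem:max}, $f>0$ on $(0,\ell)$. Hence $Bg=Sf>0$ a.e., and
Theorem~\ref{thm:PF} applies to $B$.

In case (a), if there is a nonzero null vector, then $\|B\|=1$. The space
$\ker(B-1)$ is then spanned by a positive function $g$, and we take $f=S^*g$.
In case (b), the function $g=Sf$ is a nonnegative eigenfunction of $B$ with
eigenvalue $1$. So $\|B\|=1$ and $Q\ge0$ on $Y$. The remaining claims follow
from Lemma~\ref{lem:max} applied to $f=S^*g$.
\qed

\subsection{Existence}
We minimize the action over loops with infinitely many coordinates. In this
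larger space collisions are easy to exclude, and the lemmas above force the
minimizer to be planar.

\begin{lem}\label{lem:exist}
There is a doubly symmetric solution $(x,y)$ with $\dot x\ge0$ and $y\ge0$ on
$[0,\ell]$.
\end{lem}

\noindent\textbf{Proof:}
For a sequence $F=(f_1,f_2,\dots)$ with $f_k\in X\cup Y$ and
$\sum_k\int_0^T\dot f_k^2<\infty$ put
\[
 \rho_j=\sum_k(\Delta_jf_k)^2,\qquad
 A(F)=\frac12\sum_k\int_0^T\dot f_k^2+\frac12\sum_j\int_0^T\phi(\rho_j).
\]
The curve $(\sin(2\pi t/T),\sin(4\pi t/T))$ has only one double point, reached
at $t=0$ and $t=T/2$. Since $N$ is odd, it generates a choreography without
collisions. So $\inf A<\infty$.

\noindent\textbf{Step 1.} {\em The infimum is attained.}
Give $X\oplus Y$ the scalar product $\int_0^T\dot f\dot g$. To $F$ we attach
$G=\sum_kf_k\otimes f_k$. This is a positive semidefinite trace class operator
which preserves $X$ and $Y$. By the spectral theorem every such operator is
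obtained in this way. We have
\[
 \sum_k\int_0^T\dot f_k^2=\operatorname{tr}G,\qquad
 \rho_j(t)=\langle Ge_{j,t},e_{j,t}\rangle,
\]
where $e_{j,t}$ represents the functional $f\mapsto\Delta_jf(t)$. Along a
minimizing sequence the traces are bounded, so a subsequence converges in the
weak operator topology. The limit is positive semidefinite and preserves $X$
and $Y$, and the functions $\rho_j$ converge pointwise. Fatou's lemma, applied
to the trace and to $\int\phi(\rho_j)$, shows that the limit gives a minimizer
$F$.

\noindent\textbf{Step 2.} {\em There are no collisions.}
Since $A(F)<\infty$, we have $\rho_j>0$ a.e. Put $w_j=\rho_j^{-1-\alpha/2}$.
Take $f\in X\cup Y$ and $\varepsilon>0$, and add $\sqrt\varepsilon f$ to $F$ as
a new term. By minimality,
\[
 \sum_j\int_0^T
 \frac{\phi(\rho_j)-\phi(\rho_j+\varepsilon(\Delta_jf)^2)}{\varepsilon}\,dt
 \le\int_0^T\dot f^2\,dt .
\]
The integrands on the left are nonnegative and converge a.e.\ as
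$\varepsilon\to0$. By Fatou's lemma,
\begin{equation}\label{eq:psd}
 \frac12\sum_j\int_0^Tw_j(\Delta_jf)^2\,dt\le\int_0^T\dot f^2\,dt
 \qquad\text{for all }f\in X\cup Y.
\end{equation}
By the Cauchy--Schwarz inequality, each $\sqrt{\rho_j}$ is H\"older continuous
with exponent $1/2$. Suppose that $\rho_j(t_0)=0$. Then
$w_j(t)\ge C|t-t_0|^{-1-\alpha/2}$ with $C>0$, so $w_j$ is not integrable near
$t_0$. But $\Delta_jf(t_0)\ne0$ for $f=\sin(2\pi t/T)$ or for
$f=\sin(4\pi t/T)$. This contradicts (\ref{eq:psd}).

\noindent\textbf{Step 3.} {\em Two coordinates suffice.}
By Step 2, $w$ is a symmetric weight, and (\ref{eq:psd}) says that $Q\ge0$ on
$X$ and on $Y$. Replacing one term $f_k$ by $\lambda f_k$ and differentiating
$A$ at $\lambda=1$, we obtain $Q(f_k)=0$. So every $f_k$ is a null vector. By
Lemmas \ref{lem:X}.a and \ref{lem:Y}.a, each $f_k$ is a multiple of one of two
fixed functions. Collecting the multiples of each, we get
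\[
 \rho_j=(\Delta_jx)^2+(\Delta_jy)^2
\]
with null vectors $x\in X$, $y\in Y$ such that $\dot x\ge0$ and $y\ge0$ on
$[0,\ell]$. The loop $q=(x,y)$ has no collisions and satisfies
$\ddot q=\sum_jw_j\Delta_jq$ with $w_j=|\Delta_jq|^{-\alpha-2}$.
\qed

\medskip
\noindent\textbf{Proof of Theorem~\ref{thm:eight}:}
Let $q=(x,y)$ be {\em any} doubly symmetric solution with $\dot x\ge0$ and
$y\ge0$ on $[0,\ell]$. One exists by Lemma~\ref{lem:exist}. Let $Q$ be its
form.

Each of the functions $\Delta_1x$, $\Delta_1y$ has mean zero, so it vanishes
somewhere, while the vector $\Delta_1q$ never vanishes. Therefore $x\ne0$ and
$y\ne0$. Moreover $\Delta_1q(t)$ is vertical at one moment and horizontal at
another, so it takes infinitely many directions. Hence
\begin{equation}\label{eq:conic}
 \text{a quadratic form on $\Real^2$ which vanishes at all $\Delta_1q(t)$ is
 zero.}
\end{equation}
Lemmas \ref{lem:X} and \ref{lem:Y} now give
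\begin{equation}\label{eq:sign}
 Q\ge0\text{ on }X\oplus Y\oplus Z,\quad\text{with equality exactly on }
 \operatorname{span}(x,y,1).
\end{equation}

By Lemma~\ref{lem:convex} and (\ref{eq:sign}), $A(p)\ge A(q)$ for all
$p\in\Lambda_d$. Equality holds if and only if $p=Mq+c$ with $M$ linear and
$|M\Delta_jq|=|\Delta_jq|$ for all $j$ and $t$. By (\ref{eq:conic}) the last
condition means that $M^TM$ is the identity. This proves (3) for $q$.

If $\tilde q$ is another solution satisfying the conditions in (1), then by the
same argument it is a minimizer. So $\tilde q=Mq+c$ with $M\in O(2)$. Since both
loops lie in $X\times Y$, we have $c=0$ and $M$ is diagonal. The inequalities
(\ref{eq:shape}) force $M$ to be the identity. This proves (1).

We pass to (2). Lemma~\ref{lem:X}.b gives $\dot x>0$ on $[0,\ell)$.
Lemma~\ref{lem:Y}.b gives $y>0$ on $(0,\ell)$ and $\dot y=Uv$. The function $y$
is analytic and not constant, so $v$ does not vanish on any interval. As $v$ is
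nonincreasing and $\int_0^\ell Uv=0$, there is $t_*\in(0,\ell)$ with $v>0$ on
$(0,t_*)$ and $v<0$ on $(t_*,\ell)$. For $0<s<t_*$ we have $\dot y\ge v(s)>0$
a.e.\ on $[0,s]$, hence everywhere on $[0,s]$. In the same way $\dot y<0$ on
$(t_*,\ell]$.

In particular $\dot q$ never vanishes. The arc $q((0,\ell))$ is a graph in the
open first quadrant, and its three symmetric images lie in the other three open
quadrants. So the only self-intersection is $q(0)=q(T/2)=0$. The two velocities
there are $(\pm\dot x(0),\dot y(0))$, and they are linearly independent.

Finally, for $p=(p^1,p^2)\in\Lambda_2$,
\[
 d^2A(q)(p,p)=Q(p^1)+Q(p^2)+\frac{\alpha+2}2\sum_j\int_0^T
 \frac{(\Delta_jq\cdot\Delta_jp)^2}{|\Delta_jq|^{\alpha+4}}\,dt .
\]
By (\ref{eq:sign}) this is nonnegative. It vanishes if and only if $p=Mq+c$ and
$\Delta_jq\cdot M\Delta_jq=0$ for all $j$ and $t$. By (\ref{eq:conic}) this
means that $M$ is antisymmetric. This proves (4).
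\qed

\section{Three bodies - uniqueness under weaker assumptions}
\label{sec:three}
In this section $N=3$, and $\alpha>0$ is still arbitrary. Let
\[
 \Pi f(t)=\tfrac13\big(f(t)+f(t+T/3)+f(t+2T/3)\big).
\]
This projection is orthogonal for $\int_0^T\dot f\dot g$, it preserves each of
$X,Y,Z,W$, and $\Delta_j\Pi f=0$. Hence for every weight
\begin{equation}\label{eq:cm}
 Q(f)=Q(f-\Pi f)+\int_0^T(\Pi\dot f)^2\,dt .
\end{equation}

\subsection{Topological characterizations}
For an odd loop the three bodies are collinear at every $t\in\frac T6\Integer$,
because one of them is at the origin and the other two are opposite.

\begin{thm}\label{thm:top}
Let $q$ be a planar solution of period $T$ for $N=3$.
\begin{enumerate}
\item If $q$ is odd and the bodies are collinear only for
$t\in\frac T6\Integer$, then $q=Mq_*$ with $M\in O(2)$.
\item If $q$ is doubly symmetric and is injective on $\Real/T\Integer$ except
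for $q(0)=q(T/2)$, then $q=(\pm x_*,\pm y_*)$.
\end{enumerate}
\end{thm}

\noindent\textbf{Proof:}
In both cases $q=(x,y)$ is odd. The center of mass $\Pi q$ has zero
acceleration and is periodic and odd, so $\Pi q=0$.

(1) It is enough to show that the form $Q$ of $q$ is nonnegative on odd
functions. Then $A(q_*)\ge A(q)$ by Lemma~\ref{lem:convex}, and
Theorem~\ref{thm:eight}(3) gives the claim. By (\ref{eq:cm}) and density we may
restrict ourselves to smooth odd $f$ with $\Pi f=0$. We use the classical
argument of Jacobi, applied to the matrix form of the equations of motion
(compare \cite{Ts}).

Let $E\subset\Real^3$ be the plane of vectors with zero sum, and put
\[
 \xi_f(t)=\big(f(t),f(t+T/3),f(t+2T/3)\big)\in E .
\]
Define a symmetric operator $L(t)$ on $E$ by
$\langle L\xi,\xi\rangle=\sum_{i<k}r_{ik}^{-\alpha-2}(\xi_i-\xi_k)^2$, where
$r_{ik}(t)$ are the mutual distances for $q$. With $\xi=\xi_f$, the function
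$|\dot\xi|^2-\langle L\xi,\xi\rangle$ is even and has period $T/3$, and
\[
 Q(f)=2\int_0^{T/6}\big(|\dot\xi|^2-\langle L\xi,\xi\rangle\big)\,dt .
\]
Let $D(t):\Real^2\to E$ have the columns $\xi_x(t)$ and $\xi_y(t)$. Then
$\ddot D=-LD$. By assumption $D$ is invertible on $(0,T/6)$.

Put $e=(0,1,-1)$ at $t=0$ and $e=(1,0,-1)$ at $t=T/6$. At these two moments the
vector $\xi_g$ is parallel to $e$, and $\dot\xi_g$ is orthogonal to $e$, for
every smooth odd $g$. Hence $D^T\dot D=0$ at both ends. The matrix
$D^T\dot D-\dot D^TD$ is constant, so $D^T\dot D$ is symmetric for all $t$.

At each end the image of $D$ is the whole line $\Real e$, because there is no
collision. Let $c_0$ span the kernel of $D$ there. Then $\dot Dc_0$ is
orthogonal to $e$. It is not zero, since otherwise $Dc_0$ would vanish
identically. It follows that $\det D$ has a simple zero at each end. The vector
$\operatorname{adj}(D)\,\xi$ also vanishes there, because $\xi$ lies in the
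image of $D$. Therefore $c=D^{-1}\xi$ extends smoothly to $[0,T/6]$. From
$\xi=Dc$, $\ddot D=-LD$ and the symmetry of $D^T\dot D$ we obtain
\[
 |\dot\xi|^2-\langle L\xi,\xi\rangle
 =|D\dot c|^2+\frac d{dt}\langle\dot Dc,Dc\rangle .
\]
The boundary terms vanish, so $Q(f)=2\int_0^{T/6}|D\dot c|^2\,dt\ge0$.

(2) By (\ref{eq:sym}), a zero of $x$ or of $y$ in $(0,T/4)$ would give a second
self-intersection. After reflections in the axes we may assume that $x,y>0$ on
$(0,T/4)$. Then $x>0>y$ on $(T/4,T/2)$. For $t\in(0,T/6)$ the points $q(t)$ and
$q(t+T/3)$ thus lie in the first and the fourth open quadrant. They are not on
one line through the center of mass, so the bodies are not collinear. The set
of collinear moments is invariant under $t\mapsto-t$ and $t\mapsto t+T/3$, so
it equals $\frac T6\Integer$. By (1), $q=Mq_*$, and $M$ is diagonal because
$q\in X\times Y$.
\qed

\subsection{The cyclic symmetry}
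We now keep only the first condition in (\ref{eq:sym}), so that no reversal of
time is imposed. For $d=2$ this is the $\Integer_6$ class of \cite{Ch}.

\begin{thm}\label{thm:cyclic}
Let $N=3$ and $d\ge2$. Consider the loops $p=(p^1,p')\in H\times H^{d-1}$ with
\[
 p^1(t+T/2)=-p^1(t),\qquad p'(t+T/2)=p'(t).
\]
The minimizers of $A$ in this class are exactly the time translates of the
loops $(\pm x_*,\,y_*e+c)$, where $e,c\in\Real^{d-1}$ and $|e|=1$.
\end{thm}

\noindent\textbf{Proof:}
Let $Q$ be the form of $q_*$ and let $p$ be a loop in the class. The function
$g=p^1-\Pi p^1$ satisfies $g(t+T/2)=-g(t)$, so it has a zero. A translation of
time preserves the class and the action, so we may assume that $g(0)=0$.

Write $g=g_X+g_W$ with $g_X\in X$ and $g_W\in W$. Then $g_W(0)=0$ and
$\Pi g_W=0$. Since $g_W$ is even, $g_W(T/3)=g_W(2T/3)$, and so both values are
zero. Hence $g_W$ vanishes on $\frac T6\Integer$, and the function
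\[
 \tilde g(t)=g_W(t)\,\sgn\sin(6\pi t/T)
\]
belongs to $H$. It is odd and has period $T/2$, so $\tilde g\in Y$. The sign
factor has period $T/3$, which gives $Q(\tilde g)=Q(g_W)$. Moreover
$\tilde g(T/6)=0$, while $y_*(T/6)>0$. By (\ref{eq:sign}) we conclude that
$Q(g_W)>0$ unless $g_W=0$.

Now (\ref{eq:cm}) gives
\[
 Q(p^1)=Q(g_X)+Q(g_W)+\int_0^T(\Pi\dot p^1)^2\,dt\ge0 .
\]
Equality requires that $g_W=0$ and that $\Pi p^1$ is constant, hence zero. So
it requires $p^1\in X$. The coordinates of $p'$ belong to $Y\oplus Z$, where
$Q\ge0$. By Lemma~\ref{lem:convex}, $A(p)\ge A(q_*)$, and equality implies
$p\in\Lambda_d$. By Theorem~\ref{thm:eight}(3) the minimizers are therefore the
time translates of those loops $Mq_*+c$ which belong to the class. These are the
loops listed in the theorem.
\qed

\section{Some final remarks}
\label{sec:final}
Some condition on the shape is necessary in Theorem~\ref{thm:eight}(1). Indeed,
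if $k>1$ is odd and coprime to $N$, then $k^{-2/(\alpha+2)}q_*(kt)$ is another
doubly symmetric solution of period $T$.

For $N\ge5$ we have not proved the analogues of Theorems \ref{thm:top} and
\ref{thm:cyclic}, nor the convexity of the lobes. All our uniqueness statements
assume at least one symmetry besides the choreographic one. They do not cover
the SuperEight and the chain of six bodies from \cite{KZ}. For those orbits the
transversal coordinate changes sign within a quarter of the period, so the
positivity used in Lemma~\ref{lem:Y} is not available.

\begin{thebibliography}{MMM}

\bibitem[AC]{AC} A. Albouy and A. Chenciner, \emph{Le probl\`eme des $n$ corps
et les distances mutuelles}, Invent. Math. 131 (1998), 151--184.

\bibitem[BT]{BT} V. Barutello and S. Terracini, \emph{Action minimizing orbits
in the $n$-body problem with simple choreography constraint}, Nonlinearity 17
(2004), 2015--2039.

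\bibitem[Ch]{Ch} A. Chenciner, \emph{Action minimizing solutions of the
Newtonian $n$-body problem: from homology to symmetry}, Proceedings of the ICM
(Beijing, 2002), Vol. III, 279--294.

\bibitem[CM]{CM} A. Chenciner and R. Montgomery, \emph{A remarkable periodic
solution of the three-body problem in the case of equal masses}, Ann. of Math.
152 (2000), 881--901.

\bibitem[Co]{Co} R. Connelly, \emph{Rigidity and energy}, Invent. Math. 66
(1982), 11--33.

\bibitem[FM]{FM} T. Fujiwara and R. Montgomery, \emph{Convexity of the figure
eight solution to the three-body problem}, Pacific J. Math. 219 (2005),
271--283.

\bibitem[FT]{FT} D. L. Ferrario and S. Terracini, \emph{On the existence of
collisionless equivariant minimizers for the classical $n$-body problem},
Invent. Math. 155 (2004), 305--362.

\bibitem[KZ]{KZ} T. Kapela and P. Zgliczy\'nski, \emph{The existence of simple
choreographies for the $N$-body problem - a computer-assisted proof},
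Nonlinearity 16 (2003), 1899--1918.

\bibitem[M]{M} C. Moore, \emph{Braids in classical dynamics}, Phys. Rev. Lett.
70 (1993), 3675--3679.

\bibitem[Mo]{Mo} R. Montgomery, \emph{Fitting hyperbolic pants to a three-body
problem}, Ergodic Theory Dynam. Systems 25 (2005), 921--947.

\bibitem[RS]{RS} M. Reed and B. Simon, \emph{Methods of Modern Mathematical
Physics IV. Analysis of Operators}, Academic Press, 1978.

\bibitem[St]{St} O. Stavriianov, \emph{The figure eight is the unique action
minimiser in its symmetry class}, arXiv:2612.12537.

\bibitem[Ts]{Ts} A. Tsygvintsev, \emph{On some collinear configurations in the
planar three-body problem}, arXiv:2211.02512.

\bibitem[Y]{Y} G. Yu, \emph{Simple choreographies of the planar Newtonian
$N$-body problem}, Arch. Ration. Mech. Anal. 225 (2017), 901--935.

\end{thebibliography}
\end{document}
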